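# Entire Curves on p-adic K3 Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** An entire curve on a variety over a nonarchimedean field is a rigid analytic map from the affine line. We prove that every K3 surface over $\mathbb C_p$ carries a Zariski dense entire curve, with no hypothesis on $p$, on the Picard lattice, or on the reduction. It follows that a surface of Kodaira dimension at most zero carries such a curve exactly when its irregularity vanishes.

## 1. Introduction

Let $K$ be an algebraically closed field of characteristic zero, complete for a nonarchimedean absolute value, with residue characteristic $p>0$. The basic example is $\mathbb C_p$. An *entire curve* on a projective variety $X$ over $K$ is a rigid analytic map $\mathbb A^1\to X$. It is *degenerate* if its image is not Zariski dense.

Entire curves are much scarcer over $K$ than over $\mathbb C$. They are constant on curves of positive genus [Be] and on abelian varieties [Ch2]. Hence they are degenerate whenever $X$ is smooth with positive irregularity [Ch1], [ACW, Corollary 2.3]. Rational surfaces have nondegenerate ones. In Kodaira dimension at most zero, this leaves K3 surfaces and their Enriques quotients.

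The problem of deciding whether entire curves on K3 surfaces must be degenerate goes back to Cherry [Ch1, Ch3], who expected that they are. Over $\mathbb C$, elliptic and Kummer K3 surfaces are dominated by $\mathbb C^2$ [BL], and the Oka property has been announced for all K3 surfaces [OA]. Over $K$, Morrow and Rosso [MR] conjecture that every variety which is special in Campana's sense, for instance a K3 surface, receives a Zariski dense analytic map from a big open subset of some algebraic group. We prove that **every K3 surface over $K$ has a Zariski dense entire curve** (Theorem 8). This settles Cherry's problem over $K$. It also proves the Morrow–Rosso conjecture for these surfaces, with the additive group as the source.

The mechanism is as follows. A cycle of rational curves on $X$ deforms to a family of Tate curves, parametrized by a map $F(q,z)$. This map pulls the symplectic form back to $d(q^N)\wedge dz/z$. The annulus $t\mapsto F(\lambda t,t^e)$ runs around the cycle, but it ends when $|\lambda t|$ becomes too large. Before that happens, we let it cross one curve of the cycle through the polynomial
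$$(p+1)v^p-pv^{p+1}$$
instead of a monomial. This multiplies the winding number $e$ by $(p+1)/p$. The product $e\lambda^N$ is conserved, so $|\lambda|$ decreases and the annulus can continue. We repeat this forever.

The paper is organized as follows. Section 2 constructs the Tate family from the rational curves supplied by Chen, Gounelas and Liedtke [CGL]. Section 3 proves a gluing lemma for infinitely many approximate pieces. In Section 4 we build discs that fill the holes left by cusps and ramification points. No assumption is made on the singularities of the rational curves or on how they meet. Section 5 assembles the entire curve.

Throughout, $X$ is a projective K3 surface over $K$ and $\omega$ is a nonzero regular $2$-form. Radii lie in $|K^*|$, and a *circle* is an affinoid $\{|t-c|=r\}$. The symbols $O(\cdot)$ and $o(\cdot)$ stand for analytic functions with the indicated bounds.

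## 2. Rational Curves and a Tate Family

The surface $X$ is not uniruled. We use three further facts:

- Some ample divisor on $X$ is supported on rational curves [MM].
- $X$ contains infinitely many rational curves [CGL, Theorem A].
- Every component of the space of nonconstant stable maps of arithmetic genus one to $X$ has dimension at least one [CGL, §2.3].

**Lemma 1.** *There are a connected finite union $D$ of rational curves and a rational curve $R\not\subset D$, with normalization $\nu:\mathbb P^1\to R$, such that $\nu(0),\nu(1),\nu(\infty)\in D$.*

*Proof.* Choose $D$ to contain the support of an ample divisor and to have at least $\operatorname{rank}\operatorname{Pic}(X)+3$ components. Then $D$ is connected, and $X\setminus D$ has three units that are multiplicatively independent modulo constants. They satisfy a polynomial relation.

Suppose the normalization of a rational curve not in $D$ has at most two points over $D$. The three units restrict to monomials in a suitable coordinate on it. So the ratio of some two monomials of the relation is constant on that curve. There are finitely many such ratios, and each is a nonconstant function on $X$. Since $X$ is not uniruled, their fibres contain only finitely many rational curves. Any other rational curve not in $D$ can serve as $R$. ∎

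**Proposition 2.** *After rescaling $\omega$, there are integers $m,N\ge1$, a convergent series $Q(q)=q^m(1+O(q))$, and an analytic map $F(q,z)$ to $X$, defined for small $q\ne0$ and $z\in\mathbb G_m$, such that*
$$F(q,Q(q)z)=F(q,z)\qquad\text{and}\qquad F^*\omega=d(q^N)\wedge dz/z .$$
*Over each closed annulus in $z$, the map extends analytically to $q=0$, with $F(0,z)=\nu(z)$.*

*Proof.* If $\nu(0)=\nu(\infty)$, identify these two points of $\mathbb P^1$. Otherwise join them by a shortest chain of normalized components of $D$. We get a stable map whose source is a cycle and whose components map birationally onto distinct curves. It moves in a nonconstant family $\mathcal C$ over a smooth pointed curve.

If the image were constant, the components of a general fibre would map birationally onto the same curves, with finitely many possible nodes. The family would then be constant. Hence $\mathcal C$ dominates $X$. Nearby singular fibres are cycles of rational curves, so the general fibre is smooth.

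Over a small disc in the base, choose a section through the point $1\in\mathbb P^1$, and contract the other components of the central fibre. The result is a Weierstrass family with nodal central fibre. Its $j$-invariant is that of the Tate curve with a convergent parameter $Q$ vanishing at the center. Both families have invertible $c_4$ and $c_6$, so they are isomorphic near the center. Tate's series [Si, Theorem V.3.1] now define $F$. At $Q=0$ they parametrize the smooth part of the nodal cubic. After inverting $z$ if necessary, $F(0,z)=\nu(z)$.

Regular $1$-forms on a Tate curve are multiples of $dz/z$. Hence $F^*\omega=db\wedge dz/z$ for a nonconstant analytic function $b$ on the base, vanishing at the center. Choose the parameter $q$ so that $b$ is a constant times $q^N$. Then rescale $q$ and $\omega$. ∎

We also need coordinates along an arbitrary rational curve, whose normalization we again call $\nu$. Let $V\subset\mathbb A^1$ be a connected affinoid on which $\nu$ is an immersion. The bundle $\nu^*T_X$ is free on $V$. By the tubular neighborhood theorem [Ki], the graph of $\nu$ has a neighborhood in $V\times X$ that is a product of $V$ and a polydisc. Choosing a normal vector field, we obtain a map $\Psi(u,\eta)$, for $u\in V$ and small $\eta$, with
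$$\Psi(u,0)=\nu(u),\qquad \Psi^*\omega=(1+O(\eta))\,d\eta\wedge du .$$
It is étale along $\eta=0$. Two choices differ by a substitution $(u+O(\eta),\,\eta+O(\eta^2))$, so the choice will not matter.

**Lemma 3.** *Let $Z\subset\mathbb A^1$ be a connected affinoid and $\varphi:Z\to V$ an étale map. Let $G(q,z)$ be an analytic map to $X$, for small $q$ and $z\in Z$, with $G(0,z)=\nu(\varphi(z))$. Suppose $G^*\omega=(1+O(q))\,d(q^n)\wedge\vartheta$ for a nonzero $1$-form $\vartheta$ on $Z$. Then*
$$G=\Psi\bigl(\varphi+O(q),\ q^n\vartheta/d\varphi+O(q^{n+1})\bigr).$$

*Proof.* Write $G=\Psi(\varphi+O(q),\,q^b\eta_0+O(q^{b+1}))$ with $b\ge1$ and $\eta_0\neq0$. The leading term of $G^*\omega$ is $d(q^b)\wedge\eta_0\,d\varphi$. ∎

## 3. Gluing

This section solves a nonlinear Cousin problem with explicit weights. Write $|t|_+=\max(1,|t|)$ and fix $0<\kappa<1$. A *pattern* consists of:

- circles $|t|=r>1$, whose radii form a finite sequence or tend to infinity;
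- pairwise disjoint closed discs $|t-c|\le r$ with $\kappa|c|_+\le r<|c|_+$. They miss those circles, and each bounded set meets finitely many of them.

The circles and the boundaries of the discs are the *seams*. They cut $\mathbb A^1$ into closed *pieces*, among which are the discs. The pieces form an admissible covering whose overlaps are the seams.

Fix a *width* $W>0$. The *box* over a piece or seam $E$ is $\{(t,\xi): t\in E,\ |\xi|\le W/|t|_+\}$. For a pair of functions on $E$ or on its box, put
$$\|(A,B)\|=\sup\ \max\bigl(|A|/|t|_+,\ |B|\,|t|_+/W\bigr).$$

**Lemma 4.** *Let $\varepsilon<\kappa$. For each seam $C$, let $T_C^{\rm in}$ and $T_C^{\rm out}$ be analytic maps on the box over $C$ that differ from the identity by pairs of norm at most $\varepsilon$. Then each piece $E$ has an analytic map $S_E(t)=(t+A_E(t),B_E(t))$ into its box, with $\|(A_E,B_E)\|\le\varepsilon$, such that*
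$$T_C^{\rm in}\circ S_E=T_C^{\rm out}\circ S_{E'}\quad\text{on }C$$
*whenever $E$ and $E'$ adjoin $C$ from inside and outside. If the data depend analytically on a point of a reduced affinoid, so does the solution.*

*Proof.* We first solve the linear problem of prescribing the jumps $(A_E,B_E)-(A_{E'},B_{E'})$. Let $(A,B)$ be a pair of norm at most $1$ on one seam. We split it into a part analytic inside and a part analytic outside.

For $B$, take the nonnegative and the negative powers in its Laurent expansion about the center of the seam. For $A$ on a circle $|t|=r$, take the powers $\ge2$ and the powers $\le1$. The inner part is then at most $|t|^2/r$. For $A$ on the boundary of a disc with center $c$, take the nonnegative and negative powers of $t-c$. If $|c|>1$, also move the degree one Taylor polynomial at $0$ of the outer part to the inner part. The new outer part is at most $|t|^2/|c|$ for $|t|<|c|$.

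By the Cauchy estimates, all these parts have norm at most $1$ on their respective sides. On a fixed bounded set they tend to zero as the seam goes to infinity. Assign the inner part to all pieces inside the seam and minus the outer part to all pieces outside, and sum over the seams. This gives a linear solution operator of norm at most $1$.

The equations of the lemma say that the jump across $C$ equals
$$(T^{\rm out}_C-{\rm id})\circ S_{E'}-(T^{\rm in}_C-{\rm id})\circ S_E .$$
On the ball of radius $\varepsilon$, the maps $t+A_E$ preserve the pieces and the seams, because $\varepsilon<\kappa$. There the displayed expression has norm at most $\varepsilon$. By the Cauchy estimates, its Lipschitz constant is at most $\varepsilon/\kappa<1$. The contraction principle gives the solution. The same argument works with coefficients in a reduced affinoid algebra. ∎

A *chart* is an analytic map $\Phi_E$ from the box over $E$ to $X$. Suppose that along each seam the two adjoining charts have the form $\Theta_C\circ T^{\rm in}_C$ and $\Theta_C\circ T^{\rm out}_C$, for a common map $\Theta_C$ and with $T_C^{\rm in},T_C^{\rm out}$ as in Lemma 4. Then the maps $\Phi_E\circ S_E$ glue.

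## 4. Caps

Let $\nu$ be the normalization of a rational curve on $X$. We call $\zeta\in\mathbb A^1$ a *cusp* if $\nu$ is not an immersion there. Given a cover $u=\varphi(w)$, we can displace it in the normal direction by a multiple of $dw/du$. This makes sense only away from cusps and ramification points. A cap fills in the missing disc.

Precisely, a *cap of order $k$* at $\zeta$ consists of a germ $\varphi(w)$ such that $\varphi-\zeta$ vanishes to order $k$ at $0$, an *exponent* $n\ge1$, and an analytic map $G(q,w)$ to $X$. The map is defined for $w$ in a fixed disc and $q$ on any sufficiently small circle $|q|={\rm const}$. On each sufficiently small circle $|w|=\rho$, we require
$$G(q,w)=\Psi\Bigl(\varphi(w)+O(q),\ \frac{q^n}{\varphi'(w)}\,(1+O(q))\Bigr)\qquad\text{as }q\to0. \tag{1}$$

Choose analytic coordinates $(x,y)$ centered at $\nu(\zeta)$, with $\omega=dy\wedge dx$, such that $x$ is nonconstant on the branches under consideration. The branch at $\zeta$ is then $x=U^\mu$, $y=g(U)$, for a local parameter $U$.

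Consider a family of maps $(x(w),y(w))$ with $x$ close to $w^{k\mu}$ on $|w|=\rho$. On that circle define
$$U=x^{1/\mu}\approx w^k,\qquad \eta=y-g(U),\qquad \Omega=\eta\,dx .$$
For a suitable $\Psi$, the normal coordinate of the family is $\Omega/du$. For differentiation $\partial$ in a parameter, we have
$$\omega(\partial,\partial_w)\,dw=\partial y\,dx-\partial x\,dy=\partial\eta\,dx-\partial x\,d\eta. \tag{2}$$
Suppose the family depends on $\sigma$, with $x=x_0+O(\sigma)$ and $\eta=\sigma^b\eta_0+O(\sigma^{b+1})$, where $b\ge1$ and $\eta_0\ne0$. The leading coefficient of (2) is $b\,\eta_0\,dx_0$. This has two consequences:

$(*)$ *The form (2) is not identically zero. The leading coefficient $\Omega_0=\eta_0\,dx_0$ of $\Omega$ is regular wherever the $\sigma$-coefficients of $x$ and $y$ are.*

We begin with a cusp, so $\mu\ge2$. For small $a\in K^{\mu-1}$, put
$$x_a=w^\mu+a_{\mu-2}w^{\mu-2}+\dots+a_0,$$
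and let $y_a$ be the part of $g(x_a^{1/\mu})$ with nonnegative exponents. Then $\Omega=(H_a+P_a)\,dw$, where $H_a$ is a polynomial of degree at most $\mu-2$ and $P_a$ has only negative exponents. We measure both by the supremum norm on $|w|=\rho$. The next lemma is a parametric form of the description by Diaz and Harris [DH] of the tangent cone to the equigeneric locus.

**Lemma 5.** *The germ $a\mapsto H_a$ from $(K^{\mu-1},0)$ to itself is finite, and $\|P_a\|=o(\|H_a\|)$ as $a\to0$. Every cusp has a cap of order one.*

*Proof.* Consider a nonconstant arc $a(\sigma)$ through $0$. If $\eta$ vanished along it, then $(x_a,y_a)$ would map the disc into the branch, and so would lift to its normalization. This would make $x_a$ the $\mu$-th power of a linear polynomial, forcing $a=0$. So $(*)$ applies. It shows that $H$ has finite order along the arc, and that $P$ has larger order. In particular, the origin is an isolated zero of $H$, and the germ is finite.

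On the normalized blowup of the ideal $I$ of coefficients of $H$, it follows that $P$ vanishes to higher order than $I$ along each divisor over $0$. So $P^l$ is locally divisible by $I^{l+1}$ for some $l$. By quasi-compactness, $\|P_a\|^l=O(\|H_a\|^{l+1})$.

Finally, finiteness provides an arc with $H_{a(q)}=q^n$. Along it $P=O(q^{n+1})$, which gives (1). ∎

To treat a simple ramification point, suppose that a second, distinct branch $x=\tilde U^{\tilde\mu}$, $y=\tilde g(\tilde U)$ passes through $\nu(\zeta)$. For two transversal axes one would use the annulus $(x,y)=(w^2,\tau/w)$. The next lemma is its replacement for arbitrary branches. Its equations resemble the string equations of the Whitham hierarchy [Kr].

**Lemma 6.** *There are a convergent series $\tau(q)$ with $\tau(0)=0$, an integer $n\ge1$, and an analytic family of maps $G=(x,y)$ on*
$$\{\,w\tilde w=\tau(q),\ \ |w|,|\tilde w|\le\rho\,\}$$
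*with the following properties. At $q=0$ it is given by $U=w^2$ and $\tilde U=\tilde w$. For $w\ne0$ it satisfies $G^*\omega=d(q^n)\wedge dw$.*

*Proof.* We cut out a space of such maps, locate its trivial points, and show that it has others.

*The equations.* Take small parameters $a_i,b_j,\tau$, together with an auxiliary parameter $s$ that translates the second branch. On $w\tilde w=\tau$ put
$$x=w^{2\mu}+\sum_{i=0}^{2\mu-1}a_iw^i+\sum_{j=1}^{\tilde\mu-1}b_j\tilde w^j+\tilde w^{\tilde\mu}.$$
Define $U=x^{1/\mu}\approx w^2$ on $|w|=\rho$, and $\tilde U=x^{1/\tilde\mu}\approx\tilde w$ on $|\tilde w|=\rho$. Let $y$ be the sum of the terms of $g(U)$ with nonnegative exponent in $w$ and the terms of $\tilde g(\tilde U)$ with positive exponent in $\tilde w$. Then $\eta=y-g(U)$ has exponents $\le-1$ in $w$, and $\tilde\eta=y-\tilde g(\tilde U)-s$ has exponents $\le0$ in $\tilde w$.

The residue of $y\,dx$ on $|w|=\rho$ is divisible by $\tau$. At $\tau=0$, the quotient is the determinant of the tangent vectors of the two components at the node. Let $Z$ be the reduced germ defined by three conditions:

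- $\eta$ has exponents $\le1-2\mu$;
- $\tilde\eta$ has exponents $\le-\tilde\mu$;
- $\tau^{-1}\operatorname{Res}(y\,dx)=0$.

These are $2\mu+\tilde\mu-1$ equations in $2\mu+\tilde\mu+1$ unknowns, and the origin satisfies them. So every component of $Z$ has dimension at least two, and $Z_0=Z\cap\{s=0\}$ has dimension at least one.

On $Z$ we have $\Omega=(c+\text{exponents}\le-2)\,dw$ for an analytic function $c$. We claim that, along any arc in $Z$ with $s$ constant,
$$\partial\eta\,dx-\partial x\,d\eta=\partial c\cdot dw. \tag{3}$$
The left side is $\partial\Omega-d(\eta\,\partial x)$, so it equals $(\partial c+\text{exponents}\le-2)\,dw$. If $\tau$ vanishes along the arc, this form is regular on the $w$-disc by (2), and (3) follows. Otherwise it is regular on the annulus. Computing (2) on $|\tilde w|=\rho$ with $\tilde\eta$ shows that it involves only $\tilde w^j\,d\tilde w$ with $j\le-1$. These are the forms $w^i\,dw$ with $i\ge-1$, and again (3) follows.

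*Trivial solutions.* Consider the locus in $Z$ where $\eta=0$. There $\tau=0$. Otherwise the equation of the first branch would vanish on the whole annulus, including the circle $|\tilde w|=\rho$, whose image is close to the second branch.

The form $\tilde\eta\,dx$ has only negative exponents. So $(*)$, applied to arcs in this locus, gives $\tilde\eta=0$. Lifting to the normalizations, we get $U=w^2+aw+U_0$ and $\tilde U=\tilde w+\tilde U_0$, where $a=a_{2\mu-1}/\mu$. The node maps to an intersection point of the first branch with the translated second branch.

For $s=0$, this forces $U_0=\tilde U_0=0$, which leaves a line $L$ with coordinate $a$. For small $s\ne0$, there are finitely many pairs $(U_0,\tilde U_0)$. At each of them the branches cross transversally, since $g-\tilde g$ is nonconstant on every branch of $U^\mu=\tilde U^{\tilde\mu}$. The residue equation then forces $a=0$. So the locus $\eta=0$ has dimension at most one.

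If $c$ is nonconstant on some arc in $Z_0$ through the origin, parametrize that arc so that $c=q^n$. The lemma then follows from (3). Suppose there is no such arc. By (3) and $(*)$, $\eta$ vanishes on $Z_0$, so $Z_0=L$. We derive a contradiction.

*A pole that cannot occur.* Let $Z'$ be the normalization of a component of $Z$. It is a surface germ, finite over the $(a,s)$-plane, and $\eta$ does not vanish identically on it. Let $\Gamma$ be any component of $\{s=0\}$ in $Z'$. At a general point of $\Gamma$, take coordinates $(a,\sigma)$ with $s=\sigma^l$, and write $\eta=\sigma^b\eta_0+\cdots$ with $\eta_0\ne0$.

Along $\Gamma$ we have $\tau=0$ and $U=w(w+a)$. Hence the $\sigma$-coefficients of $x$ and $y$ are meromorphic on $|w|\le\rho$, with poles only at $0$. Those of $\eta$ have poles only at $0$ and $-a$. Since $\eta_0$ has only negative exponents on the boundary, it is a rational function. The form $\Omega_0=\eta_0\,d(U^\mu)$ vanishes at the ramification point $w=-a/2$. It is regular at $w=-a$ by $(*)$.

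Now take the coefficient of $\sigma^b$ in (3), with $\partial=\partial_a$. It says that the derivative of $\Omega_0$ in $a$, at fixed $U$, is regular at $w=0$. So the polar part of $\Omega_0$ at $w=0$, written in the coordinate $U$, is independent of $a$. The residue is zero, and therefore
$$\Omega_0=c_0(a)\,dw+\sum_{J\ge1}\pi_J\,d\Pi_J,\qquad \Pi_J=\sum_{i=0}^{J-1}\binom{-J}{i}a^{-J-i}w^{i-J}.$$
Here $\Pi_J$ is the polar part of $U^{-J}$ at $0$, the finitely many $\pi_J$ are constants, and $c=\sigma^bc_0+\cdots$.

The terms of $\Pi_J'(-a/2)$ are rational multiples of $a^{-2J-1}$, all of the same sign. Since $\Omega_0$ is nonzero and vanishes at $-a/2$, the function $c_0$ is a nonzero polynomial in $1/a$ without constant term. In particular, $c$ has order $b$ along $\Gamma$.

Choose $\Gamma$ to minimize $b/l$. Then $c^l/s^b$ has no polar divisor, so it is regular on the normal germ $Z'$. But its restriction $c_0^l$ to $\Gamma$ has a pole at the origin. This is the desired contradiction. ∎

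We now close the $\tilde w$-end of this annulus with the rest of the second curve.

**Proposition 7.** *If a different rational curve $\tilde R$ passes through $\nu(\zeta)$, then there is a cap of order two at $\zeta$.*

*Proof.* Apply Lemma 6 to a branch of $\tilde R$. By Lemma 3, the family $G$ satisfies (1). If $\tau=0$ identically, its $w$-component is already a cap. Otherwise define $\gamma(q)$ by $d\gamma=\tau\,d(q^n)$ and $\gamma(0)=0$, so that
$$G^*\omega=d\gamma\wedge d(1/\tilde w).$$

On the normalization of $\tilde R$, choose the coordinate $t=1/\tilde U+O(\tilde U)$. Let $\tilde\Psi$ be normal coordinates along $\tilde R$. Take the pattern consisting of a large circle $|t|=r$ and small fixed discs around the cusps in $\mathbb A^1$. Its constant $\kappa$ is independent of $r$. Take $W=\delta|\gamma|$ with $\delta$ small, and regard $q$ as a parameter on a small circle. We use three kinds of charts.

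- On the bounded piece with holes, use $\Theta(t,\xi)=\tilde\Psi(t,\gamma+\xi)$.
- On the disc around a cusp, use a cap $G_1(q_1,w_1)$ from Lemma 5, with $t=\varphi_1(w_1)$ and $q_1^{n_1}=(\gamma+\xi)\varphi_1'(w_1)$. The root is analytic after we replace $q$ by a power of itself. By (1), this chart equals $\Theta\circ T$ along the seam, with $\|T-{\rm id}\|\to0$ as $q\to0$.
- For $r\le|t|\le\rho/|\tau|$, use $G(q_*,\tau(q)t)$, with $q_*^n=q^n+\xi/\tau(q)$ and $q_*$ close to $q$.

On $|t|=r$, the last chart has $1/\tilde w=t(1+O(\delta))$ and $\gamma(q_*)=\gamma+\xi(1+O(\delta))$. The coordinate on $\tilde R$ and its differential agree with $1/\tilde U$ and $d(1/\tilde U)$ up to factors $1+O(r^{-2})$. So Lemma 3 shows that this chart equals $\Theta\circ T$ with
$$\|T-{\rm id}\|=O(\delta)+O(1/(\delta r))+o(1)\qquad\text{as }q\to0 .$$

Choose $\delta$ small, then $r$ large, then $|q|$ small. Lemma 4 yields a map on $|t|\le\rho/|\tau|$ that is analytic in $q$. On the unbounded piece, the norm bound gives $A=A_1(q)t+O(1)$ and $B=O(W/t)$. Substitute $w=\tau(q)(1+A_1(q))t$. On any fixed small circle in $w$, the glued map becomes $G(q(1+O(\tau)),\,w+O(\tau))$. It therefore satisfies (1). ∎

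## 5. The Entire Curve

We can now prove the main result.

**Theorem 8.** *Let $K$ be a complete, algebraically closed nonarchimedean field of characteristic zero and residue characteristic $p>0$. Every projective K3 surface $X$ over $K$ admits an analytic map $\mathbb A^1\to X$ with Zariski dense image.*

Fix $R,\nu,F,m,N$ as in Section 2. Fix caps of order one at the cusps of $\nu$, and caps of order two at $0$ and $1$. The latter exist by Lemma 1 and Proposition 7.

We shall divide $\mathbb A^1$ into concentric blocks. The $n$-th block will cover $R$ through a polynomial $u_n(t)$, displaced in the normal direction by a $1$-form $\alpha_n(t)\,dt$.

Block $0$ uses the Chebyshev polynomials, defined by $\mathsf T_e(s+s^{-1})=s^e+s^{-e}$. Let $e>2N$ be a large prime and let $\lambda_0\in K^*$ be small. Put
$$\beta=|\lambda_0|^N,\quad t_0=1,\quad e_0=e,\quad \gamma_0=\tfrac14,\qquad u_0=\frac{\mathsf T_e+2}{4},\quad \alpha_0=\frac eN\,\lambda_0^N\,\mathsf T_N' .$$
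The critical points of $u_0$ are simple and lie over $0$ and $1$. Since $e$ and $N$ are coprime, $\alpha_0$ vanishes at none of them.

The other blocks use $\psi_k(v)=(k+1)v^k-kv^{k+1}$. Its only nonzero critical point is $v=1$. That point is simple and has value $1$. Set $k_1=2m-1$ and $k_n=p$ for $n\ge2$. For positive integers $j_n$ to be chosen, define recursively
$$d_n=e_{n-1}+mj_n=k_nM_n,\qquad e_n=(k_n+1)M_n,\qquad \lambda_n^N=\frac{k_n}{k_n+1}\lambda_{n-1}^N,\qquad\gamma_n=-k_n .$$
Choose $t_n\in K^*$ so that the following identity of monomials holds:
$$(k_n+1)(t/t_n)^{d_n}=\gamma_{n-1}(t/t_{n-1})^{e_{n-1}}(\lambda_{n-1}t)^{mj_n}. \tag{4}$$
Finally put
$$v=(t/t_n)^{M_n},\qquad u_n=\psi_{k_n}(v),\qquad t\,\alpha_n=d_n(\lambda_{n-1}t)^N=e_n(\lambda_nt)^N .$$
The integer $j_n$ counts the turns around the Tate curve between two blocks.

**Lemma 9.** *There is a constant $\Lambda$, depending only on $p,m,N$, with the following property. If $e$ is large, and $\beta$ is small in terms of $e$, then the $j_n$ can be chosen so that:*

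*(a) the $M_n$ are integers, and the absolute values in $K$ of $M_n,d_n,e_n$ lie in a finite set independent of $\beta$; moreover $m$ divides $e_n$ for $n\ge1$;*

*(b) $\beta\le|\lambda_nt_n|^N\le\beta^{1-\Lambda/e}$;*

*(c) $|t_n/t_{n-1}|^{M}\ge\beta^{-1/\Lambda}$ for $M=M_n$, and also for $M=M_{n-1}$ if $n\ge2$.*

*In particular, $|t_n|$ increases to infinity.*

*Proof.* Put $h_n=-\log|\lambda_nt_n|$ and $\ell_n=\log|t_n/t_{n-1}|$. By (4),
$$\ell_n=\frac{mj_nh_{n-1}+O(1)}{e_{n-1}+mj_n},\qquad h_n=h_{n-1}-\ell_n+\Delta_n, \tag{5}$$
where $\Delta_n=-\frac1N\log|k_n/(k_n+1)|$. The term $O(1)$ does not depend on $j_n$. For $n\ge2$, the number $\Delta_n$ is a constant $\Delta>0$.

Since $k_1$ is prime to $m$, we can choose $1\le j_1\le k_1$ with $k_1\mid d_1$. Then $m\mid e_1$. For large $h_0$ we have $h_0-O(h_0/e)\le h_1\le h_0$.

For $n\ge2$, call $j$ admissible if $p$ divides $e_{n-1}/m+j$ exactly once. Consecutive admissible values differ by at most $2p$, and any admissible choice gives (a). Let $j_n$ be the least positive admissible value for which $h_n\le h_0$. It exists, because $h_n\to\Delta$ as $j_n\to\infty$.

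The first admissible value gives $\ell_n=O(h_0/e_{n-1})$. Each further one changes $\ell_n$ by $O(h_0/e_{n-1})$. By minimality, $h_n\ge h_{n-1}-O(h_0/e_{n-1})$. We have $e_1>e$ and $e_n\ge(1+1/p)e_{n-1}$, so the total loss is $O(h_0/e)$. This proves (b).

By (5), both $M_n\ell_n$ and $M_{n-1}\ell_n$ are at least a fixed positive multiple of $h_{n-1}$. This proves (c). Finally $\lambda_n\to0$, because $|p|<1$. So (b) gives $|t_n|\to\infty$. ∎

*Proof of Theorem 8.* Choose $\theta>0$ such that $1/(2\theta)$ exceeds $\Lambda$, $N$, and the exponents of all the fixed caps. Fix $e$ so large that Lemma 9 applies and $\Lambda/e<\theta$. We then choose a small $\rho$, next a small $\delta$, and last a small $\beta$. All estimates are uniform in $n$, and $o(1)$ refers to $\beta\to0$.

*The pattern.* The circles $|t|=r_n:=|t_{n-1}t_n|^{1/2}$ separate the blocks. A point $c$ of block $n$ is *special* if $u_n'(c)=0$ or if $u_n(c)$ is a cusp. Around each special point take the disc of radius $\rho|c|_+$.

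The *core* of block $n\ge1$ is the annulus $\rho\le|v|\le1/\rho$ with the interiors of these discs removed. The core of block $0$ is obtained in the same way from $|t|\le1/\rho$. The remaining annuli are the inner and outer *collars*. By Lemma 9(c), they are nonempty for small $\beta$.

For $n\ge1$, the special values of $v$ form a fixed finite set, and $|M_n|$ is bounded below. So one small $\rho$ ensures the following for all $n$.

- The discs are disjoint and miss the collars.
- Each core maps into a fixed affinoid $V$ without cusps. On the cores, $|t|_+|u_n'|$ is bounded above and below.
- On the disc around $c$ we have $u_n=\varphi\circ w_c$. Here $\varphi$ belongs to the cap at $u_n(c)$ whose order is the ramification index at $c$. The map $w_c$ is an isomorphism onto one of finitely many discs.

This is a pattern with $\kappa=\rho$. We take the width $W=\delta\beta$.

*The charts.* On block $n$ we use
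$$\begin{aligned}
&\Psi\bigl(u_n,\ (\alpha_n+\xi)/u_n'\bigr)&&\text{on the core,}\\
&G(q,w_c(t)),\quad q^{n_G}=(\alpha_n+\xi)/w_c'&&\text{on the disc around }c,\\
&F(q,u_n(t)),\quad q^N=(\alpha_n+\xi)\,u_n/u_n'&&\text{on the collars.}
\end{aligned}$$
Here $G$ is the relevant cap and $n_G$ is its exponent. If $\alpha_n(c)\ne0$, then the right side of the equation for $q^{n_G}$ is close to a nonzero constant, so the root exists. Special points with $\alpha_n(c)=0$ occur only in block $0$. We call their discs *exceptional* and treat them last.

For $n\ge1$, the inner collar has
$$u_n=(k_n+1)(t/t_n)^{d_n}(1+O(v)),\qquad q^N=\bigl((\lambda_{n-1}t)^N+\xi t/d_n\bigr)(1+O(v)). \tag{6}$$
The outer collar has
$$u_n=\gamma_n(t/t_n)^{e_n}(1+O(1/v)),\qquad q^N=\bigl((\lambda_nt)^N+\xi t/e_n\bigr)(1+O(1/v)). \tag{7}$$
On the collar of block $0$, write $t=s+s^{-1}$ with $|s|=|t|$. Then $\alpha_0\,dt=e\lambda_0^N(s^N-s^{-N})\,ds/s$, and hence
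$$u_0=\gamma_0s^e(1+O(s^{-e})),\qquad q^N=(\lambda_0s)^N(1+O(s^{-2N}))+\frac{\xi s}{e}(1+O(s^{-2})). \tag{8}$$

For $|t_{n-1}|\le|t|\le|t_n|$, Lemma 9(b) gives
$$\beta\le|\lambda_{n-1}t|^N=O(\beta^{1-\Lambda/e}), \tag{9}$$
whereas $|\xi t|\le\delta\beta$. So on both collars in this range there is an analytic root $q$ close to $\lambda_{n-1}t$. We choose that root. In every chart, $q=O(\beta^\theta)$.

*Seams bounding a core.* Let $\Theta$ be the core chart. By Lemma 3 for a collar, or by (1) for a disc, the adjoining chart is
$$\Psi\Bigl(u_n+O(\beta^\theta),\ \frac{\alpha_n+\xi}{u_n'}\,(1+O(\beta^\theta))\Bigr).$$
Inverting $u_n$ locally, we write this as $\Theta\circ T$ with
$$T-{\rm id}=\bigl(O(\beta^\theta|t|_+),\ O(\beta^{1+\theta-\Lambda/e}/|t|_+)\bigr). \tag{10}$$
Since $\Lambda/e<\theta$, this pair has norm $o(1)$.

*Seams between blocks.* On $|t|=r_n$, abbreviate $\lambda=\lambda_{n-1}$, $e'=e_{n-1}$, $d=d_n$ and $j=j_n$. Put $\chi=\xi t/(\lambda t)^N$, so that $|\chi|\le\delta$. We compare both charts with
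$$\Theta(t,\xi)=F\bigl(\lambda t(1+\chi/e')^{1/N},\ \gamma_{n-1}(t/t_{n-1})^{e'}\bigr).$$
By (9) and Lemma 9(a), relative errors $O(\beta^\theta)$ in the two arguments of $F$ amount to a substitution of the form (10). By Lemma 9(c), the errors in (6) and (7) are of this size on the seam. This handles the chart inside the seam when $n\ge2$. For $n=1$, formula (8) gives instead
$$T-{\rm id}=\bigl(O(t^{-1}),\ O(\xi t^{-2})+O(\beta t^{-N-1})\bigr).$$
This also has norm $o(1)$, because $r_1\to\infty$ as $\beta\to0$.

For the chart outside the seam, use periodicity to replace $u_n$ by $u_nQ(q)^{-j}$. By the ultrametric inequality, $Q^j=q^{mj}(1+O(q))$ uniformly in $j$. By (4) and (6), the arguments of $F$ become
$$\lambda t(1+\chi/d)^{1/N}\qquad\text{and}\qquad\gamma_{n-1}(t/t_{n-1})^{e'}(1+\chi/d)^{-mj/N},$$
up to relative errors $O(\beta^\theta)$. These are the arguments of $\Theta(t_*,\xi_*)$, where
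$$t_*=t(1+\chi/d)^{-mj/(Ne')},\qquad 1+\chi_*/e'=(1+\chi/d)^{d/e'} .$$
Here we used $d=e'+mj$. The exponents are bounded in $K$, by Lemma 9(a). Hence $t_*=t(1+O(\delta))$ and $\chi_*=\chi(1+O(\delta))$, and so $\xi_*=\xi(1+O(\delta))$. The resulting substitution differs from the identity by a pair of norm $O(\delta)+o(1)$. For small $\delta$ and $\beta$, this is less than $\kappa/2$.

If there are no exceptional discs, Lemma 4 now produces an entire curve $f$.

*Exceptional discs.* The center $c$ of such a disc is unramified for $u_0$ and lies over a cusp. Use the notation of Lemma 5, with $w=w_c(t)$. For a large constant $\Lambda_1$, let $Y_c$ be the affinoid of small $a$ with $\|H_a\|\le\Lambda_1\beta$. It shrinks to the origin as $\beta\to0$. For $a\in Y_c$, take the meromorphic chart
$$x=x_a(w),\qquad y=y_a(w)+\frac{(\alpha_0+\xi)/w_c'-H_a(w)}{x_a'(w)} .$$
It is analytic along the seam. Since $P_a=o(\beta)$, it has there the form
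$$\Psi\bigl(u_0+o(1),\ (\alpha_0+\xi)/u_0'+o(\beta)\bigr).$$
So it differs from the core chart by a substitution within $o(1)$ of the identity. Apply Lemma 4 with parameters in $Y=\prod_cY_c$.

On an exceptional disc $E$, the image of $S_E$ is the graph of a function $\xi=b(t)$ with $|b|\le\delta\beta$. Let $H_c^*$ be the remainder of $(\alpha_0+b)/w_c'$ under Weierstrass division by $x_a'$. The glued map is analytic on this disc if $H_a=H_c^*$.

The remainders are analytic on $Y$. They are $O(\beta)$, with a constant independent of $\Lambda_1$. Take $\Lambda_1$ larger than that constant. Then $H$ and $H-H^*$ map $Y$ to the polydisc of radius $\Lambda_1\beta$, and they have the same reduction. The map $H$ is finite by Lemma 5. A map of affinoids is finite if and only if its reduction is finite [BGR, 6.3.5, Theorem 1]. So $H-H^*$ is finite. Source and target have the same dimension, so it is surjective. At a zero of $H-H^*$ we obtain an entire curve $f:\mathbb A^1\to X$.

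*Zariski density.* On the outer collar of block $n\ge2$ we have $f=F(q_n(t),z_n(t))$, with
$$|q_n/(\lambda_nt)-1|<1,\qquad |z_n|=|p|\,|t/t_n|^{e_n}.$$
Thus $q_n$ identifies the collar with an annulus in the base of $\mathcal C$, and $z_n$ defines a section of $\mathcal C$ over it. The logarithmic modulus of this annulus is $\ell_{n+1}/2+(\log\rho)/M_n$.

The $h_n$ are bounded, so (5) shows that $\ell_{n+1}\ge\Delta/2$ for infinitely many $n$. Also $M_n\to\infty$. By (9), the radii of all these annuli lie in a fixed compact subset of $(0,\infty)$. So infinitely many of them contain a common annulus of positive modulus.

On that annulus, the function $z_n/Q^{e_n/m}$ has the constant absolute value $|p|\,|\lambda_nt_n|^{-e_n}$. These constants tend to infinity, whereas a nontrivial power of $Q$ has nonconstant absolute value. Hence the $z_n$ define infinitely many distinct sections. Since $\mathcal C$ dominates $X$, the preimage of a curve in $X$ contains only finitely many sections. So no curve contains the image of $f$. ∎

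**Corollary 10.** *A smooth projective surface over $K$ of Kodaira dimension at most zero has a Zariski dense entire curve if and only if its irregularity is zero.*

*Proof.* Positive irregularity forces degeneracy [ACW, Corollary 2.3]. A surface of irregularity zero in this range is birational to $\mathbb P^2$, to a K3 surface, or to an Enriques surface. In $\mathbb P^2$, take the graph of a transcendental entire function. In the other cases, apply Theorem 8 to the K3 surface or to the K3 cover. A dominant rational map of projective varieties carries a Zariski dense entire curve to another one, after common zeros are cleared. ∎

The residue characteristic is needed only for the inequality $|p/(p+1)|<1$, which makes the radii $|t_n|$ tend to infinity. We make no claim in residue characteristic zero. Our curve is also built in a thin neighborhood of finitely many rational curves. We do not know whether every K3 surface over $\mathbb C_p$ has an entire curve that is dense in the $p$-adic topology.
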